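\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath,hyperref}

\title{An intermediate phase for the planar XY model in a weak crystal field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\osc}{osc}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\maketitle

\begin{abstract}
We show that a weak crystal field $h\cos p\theta$ does not order the XY model on the square lattice, as long as the correlation exponent of the unperturbed model satisfies
$$\eta > \frac{4}{p^2}.$$
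Combined with the recent determination of $\eta$ at the critical point, this gives a phase with unbroken symmetry and power-law correlations for every $p \geq 5$. Such a phase was predicted by Jos\'e, Kadanoff, Kirkpatrick and Nelson in 1977.
\end{abstract}

\section{Introduction}

Let $p$ be a positive integer, $\beta>0$ and $h\in\R$. The \textbf{XY model in a $p$-fold crystal field} has a spin $\theta_x\in\R/2\pi\Z$ at each site of $\Z^2$, and formal weight
$$\exp\Big(\beta\sum_{x\sim y}\cos(\theta_x-\theta_y)+h\sum_x\cos p\theta_x\Big),$$
where each edge is counted once. A \textbf{rotation} adds the same angle to every spin. The \textbf{two-point function} $G_{\beta,h}(n)$ is the limit of $\langle\cos(\theta_0-\theta_{ne_1})\rangle$ along boxes with free boundary conditions. Rotation by $\pi/p$ changes the sign of $h$, so Ginibre's inequality \cite{Gi} shows that this limit exists and is nondecreasing in $\beta$ and $|h|$. We'll say that $(\beta,h)$ is in the \textbf{intermediate phase} if every Gibbs measure is invariant under rotation by $2\pi/p$, and $G_{\beta,h}(n)$ lies between two negative powers of $n$ for large $n$.

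When $h=0$, there is a critical point $\beta_c\in(0,\infty)$ such that the two-point function decays exponentially for $\beta<\beta_c$ and is at least $1/(8n)$ for $\beta\geq\beta_c$ \cite{FS,vEL}. The recent preprint \cite{OA} shows that
\begin{equation}\label{eqn:eta}
G_{\beta,0}(n)=n^{-\eta(\beta)+o(1)}\quad\text{for }\beta\geq\beta_c,\qquad\text{with }\eta(\beta_c)=\tfrac14 .
\end{equation}
For $p\geq5$, put $\beta_p=\sup\{\beta\geq\beta_c:\eta(\beta)>4/p^2\}$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $p\geq5$. Then $\beta_p>\beta_c$, and:
\begin{enumerate}
\item[(a)] For every $\beta_1\in(\beta_c,\beta_p)$ there is an $h_0>0$ such that $[\beta_c,\beta_1]\times[-h_0,h_0]$ lies in the intermediate phase.
\item[(b)] If $\beta\in[\beta_c,\beta_p)$, $\eps>0$, and $|h|$ is small enough, then for all large $n$,
$$n^{-\eta(\beta)-\eps}\leq G_{\beta,h}(n)\leq n^{-\eta(\beta)+\eps}.$$
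\end{enumerate}
\end{theorem}

For $h\neq0$ the symmetry is discrete, and the Mermin--Wagner theorem no longer protects it. In 1977, Jos\'e, Kadanoff, Kirkpatrick and Nelson \cite{JKKN} argued that a weak field should nevertheless be irrelevant in the window $4/p^2<\eta\leq1/4$, so that a critical phase separates order from disorder once $p\geq5$. See the introduction of \cite{PDD} for the numerical evidence. Fr\"ohlich and Spencer \cite{FS} proved that the clock model, which is the limit $h\to\infty$, has such a phase when $p$ is sufficiently large, and correlation inequalities then give one for finite $h$. As far as we know, the prediction has remained open for small $p$, including the hexagonal case $p=6$. If the XY model is replaced by a Gaussian field, we get the sine-Gordon model, where the corresponding threshold was reached by Marchetti and Klein \cite{MK}; see also \cite{DH,Fa}. Those arguments use the Gaussian structure, and the XY model near $\beta_c$ is not a small perturbation of a Gaussian field on the scale of the lattice. Theorem \ref{thm:main} covers every $p\geq5$ and the whole predicted window. We don't address the complementary prediction that the field orders the model when $\eta<4/p^2$.

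Our plan is to renormalize around the XY model itself. After the spins inside large cells are integrated out, a Cauchy--Schwarz inequality bounds the cost of an imaginary shift of the remaining spins by the renormalized stiffness, uniformly in the configuration. We use such shifts, one scale at a time, to shrink the part of the perturbation that is not rotation-invariant. The invariant part is kept in a positive weight, whose correlations we never need to know. Imaginary shifts go back to McBryan and Spencer \cite{MS}. Their use on many scales, and the idea of keeping neutral terms in a positive weight, come from \cite{FS}. Our bookkeeping with polymers and charges follows \cite{BY,DH}. The outcome is Theorem \ref{thm:general}, which allows general finite-range perturbations and doesn't depend on \cite{OA}. We need \cite{OA} only to express its hypothesis in terms of $\eta$ and to check it at $\beta_c$.

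\section{The stiffness of a cell}

\begin{definition}
Let $\ell$ be a positive integer. A \textbf{cell} is a translate $Q$ of $[0,\ell]^2$ by a vector of $\ell\Z^2$. Put $J_e=\beta/2$ for the edges contained in $\partial Q$, and $J_e=\beta$ for the other edges of $Q$. For a complex vector $z$ indexed by the sites of $\partial Q$, we define
$$Z_Q(z)=\int\exp\Big(\sum_{e\subset Q}J_e\cos\nabla_e\theta\Big)\,d\theta,$$
where $\theta=z$ on $\partial Q$, and the other spins are integrated against Haar measure.
\end{definition}

The function $Z_Q$ is entire and even, is positive on real vectors, and is unchanged when a complex constant is added to $z$. Its Fourier coefficients are nonnegative, because those of $e^{J\cos\theta}$ are. So for real $a$, the ratio $Z_Q(ia)/Z_Q(0)$ is the moment generating function of a symmetric random vector, and
$$\E_Q(a)=\frac{d^2}{dt^2}\log Z_Q(ita)\Big|_{t=0}$$
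is a nonnegative quadratic form that vanishes on constants.

\begin{definition}
By the symmetries of the square, there is a number $\rho_\ell=\rho_\ell(\beta)$ such that $\E_Q(a)=\rho_\ell\,\ell^2|v|^2$ whenever $a_x=v\cdot x+c$. We call it the \textbf{stiffness} of the cell.
\end{definition}

The next inequality says that an imaginary shift costs the most when the boundary spins are aligned. It is proved with Ginibre's duplicate variables, and is a close relative of an inequality of Messager, Miracle-Sol\'e and Pfister \cite{MMP}. The use of Cauchy--Schwarz is that of Regev and Stephens-Davidowitz \cite{RSD} for Gaussians on lattices, whose inequality was carried over to convolutional exponentials by Price \cite{Pr}.

\begin{proposition}\label{thm:shift}
For all real vectors $\theta$ and $a$,
$$\frac{|Z_Q(\theta+ia)|}{Z_Q(\theta)}\leq\frac{Z_Q(ia)}{Z_Q(0)}.$$
\end{proposition}

\begin{proof}
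Let $u$ and $v$ be complex boundary values. In the double integral $Z_Q(u+v)Z_Q(u-v)$, write the two sets of interior spins as $\phi+\phi'$ and $\phi-\phi'$. This substitution is a surjective endomorphism of a torus, so it preserves Haar measure. With $\phi=u$ and $\phi'=v$ on $\partial Q$, we get
$$Z_Q(u+v)Z_Q(u-v)=\iint\exp\Big(\sum_e2J_e\cos\nabla_e\phi\,\cos\nabla_e\phi'\Big)\,d\phi\,d\phi'=\sum_nA_n(u)A_n(v),$$
where $n$ runs over families of nonnegative integers indexed by the edges, and
$$A_n(u)=\int\prod_e\sqrt{\frac{(2J_e)^{n_e}}{n_e!}}\,(\cos\nabla_e\phi)^{n_e}\,d\phi .$$
Note that $A_n(\bar u)=\overline{A_n(u)}$. Put $w=(\theta+ia)/2$, and take $(u,v)$ to be first $(w,w)$ and then $(w,\bar w)$. This gives
\[|Z_Q(\theta+ia)|\,Z_Q(0)=\Big|\sum_nA_n(w)^2\Big|\leq\sum_n|A_n(w)|^2=Z_Q(\theta)Z_Q(ia).\qedhere\]
\end{proof}

We'll write $\osc b=\max b-\min b$.

\begin{lemma}\label{thm:taylor}
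If $\theta$ and $b$ are real and $\osc b$ is small enough, then
$$\log\frac{|Z_Q(\theta+ib)|}{Z_Q(\theta)}=O((\osc b)^2),\qquad\log\frac{Z_Q(ib)}{Z_Q(0)}=\frac12\E_Q(b)+O((\osc b)^4).$$
All constants depend only on $\beta$ and $\ell$.
\end{lemma}

\begin{proof}
We can assume that $\min b=0$. Since $Z_Q$ is positive on the compact real torus, $\log|Z_Q(\theta+ib)|$ is smooth for small $b$, uniformly in $\theta$. It is even in $b$, because $Z_Q(\bar z)=\overline{Z_Q(z)}$. Both claims now follow from Taylor's theorem.
\end{proof}

\section{Polymer gases}

In this section and the next two, we fix $\beta$, $p$, $\ell$ and $\kappa$ with
$$\rho_\ell(\beta)<\kappa<\frac{p^2}{8\pi},$$
and put $\gamma=1/(4\pi\kappa)$, so that $p^2\gamma>2$. We'll choose a large integer $L$, and then a multiple $r_0$ of $\ell$ that is large depending on $L$. Put
$$M=\lceil(\log L)^2\rceil,\qquad r_j=L^jr_0,\qquad\Lambda=[-r_N,r_N]^2 .$$
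We always assume that $L\geq48$ and $L\geq8M$. Constants $C$ depend only on $\beta,p,\ell,\kappa$, and a subscript $L$ allows dependence on $L$ as well. In particular, they don't depend on $j$ or $N$.

The \textbf{skeleton} $S$ is the set of sites of $\Lambda$ on the boundaries of cells. From now on, $\int F$ means the integral over the spins in $S\setminus\partial\Lambda$, with those on $\partial\Lambda$ held at arbitrary real values.

\begin{definition}
A \textbf{$j$-block} is a closed square $r_j(x+[0,1]^2)$ contained in $\Lambda$, with $x\in\Z^2$. A \textbf{$j$-polymer} $X$ is a nonempty connected union of $j$-blocks, and $|X|$ is the number of its blocks. Blocks that share only a corner count as connected. We call $X$ \textbf{small} if $|X|\leq M$, and \textbf{large} otherwise. We call $X$ \textbf{movable} if it is small and its distance from $\partial\Lambda$ exceeds $4r_{j+1}$.
\end{definition}

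A small $j$-polymer has diameter less than $2Mr_j$. To every $j$-polymer $X$, with $j<N$, we attach a $(j+1)$-polymer $X^*$. If $X$ is not movable, $X^*$ is the union of the $(j+1)$-blocks that contain a block of $X$. If $X$ is movable, we choose a point $y_X\in X$, and take the larger union of all $(j+1)$-blocks that meet $y_X+[-2r_{j+1},2r_{j+1}]^2$.

\begin{lemma}\label{thm:geometry}
We have $3|X^*|\leq108+|X|/2$. For each $(j+1)$-block $B$, there is a set of at most $49L^2$ $j$-blocks such that every $X$ with $X^*\supseteq B$ contains one of them.
\end{lemma}

\begin{proof}
If $X$ is movable, then $|X^*|\leq36$. Otherwise, walk around a spanning tree of the blocks of $X$, and cut the walk into at most $2|X|/L+1$ pieces of at most $L$ blocks. Each piece is covered by four $(j+1)$-blocks, so $|X^*|\leq8|X|/L+4$. For the second claim, take the $j$-blocks in the square of side $7r_{j+1}$ concentric with $B$.
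\end{proof}

\begin{definition}
For $X\subseteq\Lambda$, let $D_j(X)$ be the set of complex vectors $\theta+ib$, indexed by $S\cap X$, such that
$$|b_x|<1,\qquad|b_x-b_y|<|x-y|/r_j\quad(x\neq y).$$
Let $\A_j(X)$ be the algebra of bounded holomorphic functions on $D_j(X)$ that are $2\pi$-periodic in each variable, with the supremum norm $\|\cdot\|_j$. We call $F\in\A_j(X)$ \textbf{real} if it is real on real vectors. Its component of \textbf{charge} $q\in\Z$ is
$$F_q(z)=\frac1{2\pi}\int_0^{2\pi}e^{-iq\alpha}F(z+\alpha)\,d\alpha,$$
and the \textbf{charges} of $F$ are the $q$ with $F_q\neq0$. We call $F$ \textbf{neutral} if $F=F_0$.
\end{definition}

We have $\|F_q\|_j\leq\|F\|_j$. On real vectors $|F_q|\leq e^{-|q|}\|F\|_j$, so there $\sum_qF_q$ converges uniformly to $F$. A neutral function is unchanged by adding a complex constant within its convex domain, and we extend it to $D_j(X)+i\R(1,\dots,1)$ by this rule. If $X\subseteq Y$, then $\A_j(X)\subseteq\A_j(Y)\subseteq\A_{j+1}(Y)$, and these inclusions don't increase norms.

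\begin{definition}
A \textbf{$j$-activity} $K$ assigns a function $K(X)\in\A_j(X)$ to each $j$-polymer. It is \textbf{marked} if $K(X)=0$ unless $X\supseteq[0,r_j]^2$. For $s\geq0$, we put
$$\|K\|_{j,s}=\max_B\sum_{X\supseteq B}e^{s|X|}\|K(X)\|_j,$$
where $B$ runs over $j$-blocks. For an activity $K$ and a marked activity $K^\bullet$, we put
$$\Xi(K)=\sum_{\{X_1,\dots,X_n\}}\prod_{i=1}^nK(X_i),\qquad\Xi(K,K^\bullet)=\sum_{X_0,\{X_1,\dots,X_n\}}K^\bullet(X_0)\prod_{i=1}^nK(X_i).$$
Here $n\geq0$, and all the polymers in a term are pairwise disjoint.
\end{definition}

We'll need a standard way of putting sums into this form. Suppose that we have finitely many \textbf{objects} $\omega$, each with a $j$-polymer $X_\omega$, called its support, and a function $f_\omega\in\A_j(X_\omega)$. Some objects are marked, and their supports contain $[0,r_j]^2$. Some pairs of objects with intersecting supports are declared forbidden, and a set of objects is \textbf{allowed} if it contains no forbidden pair. Let $K(Y)$ be the sum of $\prod f_\omega$ over allowed sets with no marked object whose supports have union $Y$. Define $K^\bullet(Y)$ in the same way, using sets with exactly one marked object.

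\begin{lemma}\label{thm:regroup}
The sum of $\prod f_\omega$ over all allowed sets with no marked object is $\Xi(K)$, and the sum over those with exactly one is $\Xi(K,K^\bullet)$. Put
$$\sigma=\max_B\sum_{\omega\text{ unmarked},\ X_\omega\supseteq B}e^{(s+1)|X_\omega|}\|f_\omega\|_j,$$
and define $\sigma^\bullet$ in the same way with marked objects. If $\sigma\leq1/9$, then the sets with at least two objects contribute at most $9\sigma^2$ to $K$, and at most $9\sigma\sigma^\bullet$ to $K^\bullet$, in the norm $\|\cdot\|_{j,s}$.
\end{lemma}

\begin{proof}
For the identities, split the union of the supports into connected components. No forbidden pair involves two different components.

For the estimates, we can assume $\sigma>0$. Put $v_\omega=e^{s|X_\omega|}\|f_\omega\|_j/(9\sigma)$ for unmarked $\omega$. A polymer that meets $X_\omega$ contains one of at most $9|X_\omega|$ blocks. So for every object $\omega$,
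$$\sum_{\omega'}v_{\omega'}e^{|X_{\omega'}|}\leq|X_\omega|,$$
where $\omega'$ runs over unmarked objects whose supports meet $X_\omega$. Let $t_d(\omega)$ be the sum of $\prod_{\omega'\in\Omega}v_{\omega'}$ over sets $\Omega\not\ni\omega$ of unmarked objects such that the intersection graph of $\Omega\cup\{\omega\}$ has a spanning tree of depth at most $d$ rooted at $\omega$. Then $t_0=1$ and
$$t_d(\omega)\leq\prod_{\omega'}\big(1+v_{\omega'}t_{d-1}(\omega')\big),$$
so $t_d(\omega)\leq e^{|X_\omega|}$ by induction. A nonempty $\Omega$ carries at least one factor $9\sigma\leq1$. Therefore the connected sets consisting of $\omega$ and at least one further unmarked object have total weighted norm at most $9\sigma e^{(s+1)|X_\omega|}\|f_\omega\|_j$. Now sum over the unmarked $\omega$ whose supports contain a given block, or over the marked $\omega$.
\end{proof}

\section{Imaginary shifts of charged functions}

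In this section, we'll show that a function with no small charges can be replaced, under the integral, by a much smaller function on the next scale.

\begin{definition}
A \textbf{$j$-weight} is a function of the form
$$W=\prod_{Q\subseteq\Lambda}Z_Q\cdot\prod_{0\leq i<j}\ \prod_{Y}e^{g_i(Y)},$$
where $Y$ runs over small $i$-polymers, $g_i$ is a real $i$-activity with $\|g_i\|_{i,0}\leq2^{-i}(ML)^{-2}$, and $g_i(Y)$ is neutral whenever $Y$ is movable.
\end{definition}

Note that a $j$-weight is positive on real vectors.

\begin{proposition}\label{thm:contract}
Let $\delta>0$. If $L$ is large enough, and then $r_0$ is large enough, the following holds. Let $W$ be a $j$-weight, $X$ a movable $j$-polymer, and $k\in\{1,\dots,p\}$. Suppose that every charge $q$ of $F\in\A_j(X)$ has $|q|\geq k$. Then there is a function $TF\in\A_{j+1}(X^*)$ with
$$\|TF\|_{j+1}\leq\delta L^{-k^2\gamma}\|F\|_j,$$
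such that $\int WFH=\int W(TF)H$ for every bounded measurable $H$ that doesn't depend on the spins in $X^*$. Every charge of $TF$ is a charge of $F$, and $TF$ is real if $F$ is.
\end{proposition}

\begin{proof}
Consider the function on $\R^2$ that equals $\log(L/(2|x|))/\log(L/(6M))$ for $3M\leq|x|\leq L/2$, is $1$ inside this annulus, and is $0$ outside it. Mollifying it at scale $1$ gives a smooth function $u$ with $u(x)=1$ for $|x|\leq2M$, $u(x)=0$ for $|x|\geq L$, and
$$\int_{\R^2}|\nabla u|^2\leq\frac{2\pi}{\log(L/(6M))},\qquad|\nabla u|\leq\frac1{3M\log(L/(6M))}.$$
Put
$$t=\frac{k\log L}{2\pi\kappa},\qquad a_x=t\,u\Big(\frac{x-y_X}{r_j}\Big).$$
Then $a=t$ on $X$, and $a$ vanishes outside the closed disc $\Delta$ of radius $r_{j+1}$ about $y_X$. For large $L$, its Lipschitz constant is at most $1/r_j$.

If $i<j$, a small $i$-polymer that is not movable lies within $5r_j$ of $\partial\Lambda$, so it misses $\Delta$. Thus all factors of $W$ whose supports meet $\Delta$ are neutral. Their supports have diameter at most $r_{j+1}$, and so lie in $X^*$. Cancelling the other factors, we define
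$$\Psi_\pm(z)=\frac{W(z\pm ia)}{W(z)},\qquad z=\theta+ib\in D_{j+1}(X^*).$$
We'll check that these functions are holomorphic while we estimate them.

We start with the factors $g=g_i(Y)$. Let $c$ be $b$ or $b\pm a$, so that $c$ has Lipschitz constant at most $2/r_j$. Since $g$ is neutral, we can subtract a constant and assume that $c$ vanishes at a site of $S\cap Y$. Then $\zeta\mapsto g(\theta+\zeta c)$ is holomorphic and bounded by $\|g\|_i$ for $|\operatorname{Im}\zeta|<r_j/(4Mr_i)$, and this number is at least $2$. Its Taylor coefficients at $0$ are real, so the linear term doesn't affect the real part at $\zeta=\sqrt{-1}$. Cauchy's estimate gives
$$|\operatorname{Re}g(\theta+ic)-g(\theta)|\leq32M^2(r_i/r_j)^2\|g\|_i .$$
At most $9(Lr_j/r_i)^2$ of the $i$-blocks meet $\Delta$. So all of these factors together contribute at most $CM^2L^2\sum_i\|g_i\|_{i,0}\leq C$ to $\log|\Psi_\pm|$.

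Next we take the cells that meet $\Delta$. There are at most $C(Lr_j)^2$ of them, and on each one $\osc b\leq2\ell/(Lr_j)$ and $\osc(b\pm a)\leq4\ell/r_j$. For large $r_0$, Lemma \ref{thm:taylor} shows that $Z_Q(\theta+ib)\neq0$. Combining it with Proposition \ref{thm:shift}, we get
$$\sum_Q\log\frac{|Z_Q(\theta+i(b\pm a))|}{|Z_Q(\theta+ib)|}\leq\frac12\sum_Q\E_Q(b\pm a)+C .$$
We have $\sum_Q\E_Q(b)\leq C$. On each cell, $a$ differs from its tangent affine function at a corner by $O_L(r_j^{-2})$. So $\sum_Q\E_Q(a)$ is a Riemann sum up to a small error:
$$\sum_Q\E_Q(a)=\rho_\ell\,t^2\int_{\R^2}|\nabla u|^2+O_L(1/r_j).$$
Take $r_0$ so large that this error is at most $1$. The triangle inequality for the seminorm $(\sum_Q\E_Q)^{1/2}$ now gives, as $L\to\infty$,
\begin{equation}\label{eqn:cost}
\log\|\Psi_\pm\|_{j+1}\leq\Big(\frac{\rho_\ell}{\kappa}+o(1)\Big)k^2\gamma\log L .
\end{equation}

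We define
$$TF=\Psi_+\sum_{q\geq k}e^{-qt}F_q+\Psi_-\sum_{q\leq-k}e^{qt}F_q .$$
For large $L$ we have $\sum_{q\geq k}e^{-qt}\leq2e^{-kt}=2L^{-2k^2\gamma}$. Since $\rho_\ell<\kappa$, the bound on $TF$ follows from \eqref{eqn:cost}. The functions $\Psi_\pm$ are neutral, and are complex conjugates on real vectors. This gives the claims about charges and reality.

Finally, $a$ vanishes on $\partial\Lambda$ and outside $X^*$, and $F_q(\theta+\zeta a)=e^{iqt\zeta}F_q(\theta)$ for real $\zeta$. By the invariance of Haar measure,
$$e^{iqt\zeta}\int W(\theta+\zeta a)F_q(\theta)H(\theta)$$
is independent of $\zeta\in\R$. The factors $Z_Q$ are entire, and by the argument above the other factors are holomorphic for $|\operatorname{Im}\zeta|<2$. So the expression is constant on this strip. Evaluate it at $\zeta=i$ for $q>0$ and at $\zeta=-i$ for $q<0$, and sum over $q$.
\end{proof}

\section{Weak perturbations of the XY model}

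Let $q_0$ be an integer at distance $k\geq1$ from $p\Z$. We'll call $(W,K,K^\bullet)$ a \textbf{$j$-triple} if $W$ is a $j$-weight, $K$ is a real $j$-activity, $K^\bullet$ is a marked $j$-activity, and the following holds: whenever $X$ doesn't meet $\partial\Lambda$, the charges of $K(X)$ lie in $p\Z$ and those of $K^\bullet(X)$ lie in $q_0+p\Z$.

\begin{proposition}\label{thm:step}
We can choose $L$ and $\eps_*>0$, independently of $q_0$, so that the following holds for all large $r_0$. Suppose $j\leq N-2$ and $(W,K,K^\bullet)$ is a $j$-triple with $\|K\|_{j,1}\leq2^{-j}\eps_*$. Then there is a $(j+1)$-triple $(W_+,K_+,K_+^\bullet)$ with
$$\int W\,\Xi(K)=\int W_+\,\Xi(K_+),\qquad\int W\,\Xi(K,K^\bullet)=\int W_+\,\Xi(K_+,K_+^\bullet),$$
$$\|K_+\|_{j+1,1}\leq\tfrac12\|K\|_{j,1},\qquad\|K_+^\bullet\|_{j+1,1}\leq L^{-k^2\gamma}\|K^\bullet\|_{j,1}.$$
\end{proposition}

\begin{proof}
Write $\eps=\|K\|_{j,1}$ and $\eps^\bullet=\|K^\bullet\|_{j,1}$. We'll choose $\eps_*\leq(ML)^{-2}$ after $L$, small enough for both applications of Lemma \ref{thm:regroup} below.

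First we pass to the next scale. For each $j$-polymer $X$, take an object with support $X^*$ and function $K(X)$. If $X\supseteq[0,r_j]^2$, also take a marked object with support $X^*$ and function $K^\bullet(X)$. Forbid the pairs whose original $j$-polymers intersect. With $s=2$, Lemma \ref{thm:geometry} gives $\sigma\leq C_L\eps$ and $\sigma^\bullet\leq C\eps^\bullet$. By Lemma \ref{thm:regroup}, both sums $\Xi$ are unchanged if we use the $(j+1)$-activities
\begin{equation}\label{eqn:reblock}
\sum_{X:X^*=Y}K(X)+P(Y),\qquad\sum_{X:X^*=Y}K^\bullet(X)+P^\bullet(Y),
\end{equation}
where $\|P\|_{j+1,2}\leq C_L\eps^2$ and $\|P^\bullet\|_{j+1,2}\leq C_L\eps\eps^\bullet$.

Second, we shrink the charged terms. For small $X$, let $g_j(X)$ be the neutral component $K(X)_0$ if $X$ is movable, and let it be $K(X)$ otherwise. For large $X$, put $g_j(X)=0$. If $X$ is movable, all charges of $K(X)-g_j(X)$ are at least $p$ in absolute value, and all charges of $K^\bullet(X)$ are at least $k$ in absolute value. For each movable $X$ in turn, we use Proposition \ref{thm:contract}, with these two lower bounds, to make the replacements
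$$K(X)\ \longrightarrow\ g_j(X)+T\big(K(X)-g_j(X)\big),\qquad K^\bullet(X)\ \longrightarrow\ TK^\bullet(X)$$
in \eqref{eqn:reblock}. Each sum $\Xi$ is affine in the marked or unmarked activity of $X^*$. The coefficient involves only polymers disjoint from $X^*$, so it doesn't depend on the spins in $X^*$. Hence no replacement changes either integral against $W$. Call the resulting activities $\tilde K$ and $\tilde K^\bullet$. Their norms $\|\cdot\|_{j+1,2}$ are at most $C_L\eps$ and $C_L\eps^\bullet$.

Third, we move $g_j$ into the weight. Since $\|g_j\|_{j,0}\leq\eps$, the function $W_+=W\prod_Xe^{g_j(X)}$ is a $(j+1)$-weight. To compensate, we must multiply both sums $\Xi$ by
$$\prod_{X\text{ small}}\big(1+(e^{-g_j(X)}-1)\big).$$
Apply Lemma \ref{thm:regroup} with $s=1$. As objects, take the $(j+1)$-polymers with the functions $\tilde K$, and marked copies with the functions $\tilde K^\bullet$, forbidding the pairs that intersect. For each small $X$, add an object with support $X^*$ and function $e^{-g_j(X)}-1$, belonging to no forbidden pair. This defines $K_+$ and $K_+^\bullet$, and proves the two identities. All three steps preserve reality. They also preserve the condition on charges, since a polymer that misses $\partial\Lambda$ is built from polymers that miss $\partial\Lambda$.

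It remains to bound the norms. In $K_+$, the terms $g_j(X)$ cancel the linear parts of $e^{-g_j(X)}-1$. Also, a small polymer containing the origin is movable, because $j\leq N-2$. So, up to errors of norm $C_L\eps^2$ and $C_L\eps\eps^\bullet$ respectively,
\begin{align*}
K_+(Y)&=\sum_{X\text{ large},\,X^*=Y}K(X)+\sum_{X\text{ movable},\,X^*=Y}T\big(K(X)-g_j(X)\big),\\
K_+^\bullet(Y)&=\sum_{X\text{ large},\,X^*=Y}K^\bullet(X)+\sum_{X\text{ movable},\,X^*=Y}TK^\bullet(X).
\end{align*}
From Lemma \ref{thm:geometry} and Proposition \ref{thm:contract}, we get
\begin{align*}
\|K_+\|_{j+1,1}&\leq49e^{108}L^2\big(e^{-M/2}+\delta L^{-p^2\gamma}\big)\eps+C_L\eps^2,\\
\|K_+^\bullet\|_{j+1,1}&\leq e^{108}\big(e^{-M/2}+\delta L^{-k^2\gamma}\big)\eps^\bullet+C_L\eps\eps^\bullet .
\end{align*}
Recall that $p^2\gamma>2$ and $k\leq p$, and that $e^{-M/2}$ decays faster than any power of $L$. We get the required bounds by choosing $\delta$ small, then $L$ large, and then $\eps_*$ small.
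\end{proof}

\begin{definition}
A \textbf{$p$-fold perturbation of range $R$ and size $\lambda$} is a family $U=(U_x)_{x\in\Z^2}$ with the following properties. Each $U_x$ is a real trigonometric polynomial in the spins of $x+[-R,R]^2$, of degree at most $R$ in each spin. It is invariant under rotation by $2\pi/p$, and $|U_x|\leq\lambda$. We write $\langle\cdot\rangle_n^{U,\xi}$ for the Gibbs measure on the spins in $(-n,n)^2$ with weight
$$\exp\Big(\beta\sum_{x\sim y}\cos(\theta_x-\theta_y)+\sum_xU_x(\theta)\Big),$$
when all other spins are fixed to $\xi$.
\end{definition}

We don't assume that $U$ is ferromagnetic or translation-invariant.

\begin{theorem}\label{thm:general}
Suppose that $\rho_\ell(\beta)<\kappa<p^2/(8\pi)$ for some $\ell$, and let $R\geq1$. Then there is a $\lambda>0$ with the following property. If $m:\Z^2\to\Z$ is finitely supported and $\sum_xm_x$ is at distance $k\geq1$ from $p\Z$, then
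$$\big|\langle e^{im\cdot\theta}\rangle_n^{U,\xi}\big|\leq A\,n^{-k^2/(4\pi\kappa)}$$
for every $n\geq1$, every $\xi$, and every $p$-fold perturbation $U$ of range $R$ and size $\lambda$. The constant $A$ doesn't depend on $n$, $\xi$ or $U$. In particular, every Gibbs measure of such a model is invariant under rotation by $2\pi/p$.
\end{theorem}

\begin{proof}
Fix $L$, $\eps_*$ and $r_0>2R$ as in Proposition \ref{thm:step}, with $\eps_*$ so small that $e^{4L^2\eps_*}\leq3/2$. It suffices to treat $n=r_N$ with $N$ large. For other large $n$ we condition on the spins outside $(-r_N,r_N)^2$, where $r_N\leq n<Lr_N$, and bounded $n$ are absorbed in $A$.

We'll construct a $0$-triple with $q_0=\sum_xm_x$. Treat the spins outside $\Lambda$ as constants. For each $x$ such that $x+[-R,R]^2$ meets $\Lambda$, take an object with function $e^{U_x}-1$, supported on the at most four $0$-blocks that meet this square. Take one marked object with function $e^{im\cdot\theta}$, supported on a fixed square of $0$-blocks that contains $[0,r_0]^2$ and the support of $m$. Forbid no pairs. These functions also depend on spins off the skeleton, and for the moment we measure them by the supremum over $|\operatorname{Im}\theta_y|<1$ for all $y\in\Lambda$. The proof of Lemma \ref{thm:regroup} works for this norm too, since it only uses submultiplicativity. For $\lambda\leq1$, the norm of $e^{U_x}-1$ is at most $\lambda$ times a constant depending on $R$. So we have
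$$\prod_xe^{U_x}=\Xi(V),\qquad e^{im\cdot\theta}\prod_xe^{U_x}=\Xi(V,V^\bullet),$$
where, for any fixed $s$, the weighted norm of $V$ tends to $0$ with $\lambda$, and that of $V^\bullet$ is bounded once $\sigma\leq1/9$. These bounds are uniform in $N$, $\xi$ and $U$, and only the second depends on $m$.

Now integrate out the spins off the skeleton. The unperturbed weight becomes a constant multiple of $W_0=\prod_QZ_Q$. Let $K_0(X)$ and $K_0^\bullet(X)$ be the conditional expectations of $V(X)$ and $V^\bullet(X)$ given the skeleton, in the unperturbed model. The interiors of the cells are conditionally independent, so
\begin{equation}\label{eqn:ratio}
\langle e^{im\cdot\theta}\rangle_n^{U,\xi}=\frac{\int W_0\,\Xi(K_0,K_0^\bullet)}{\int W_0\,\Xi(K_0)}.
\end{equation}
Each conditional expectation is an integral over the real spins inside the cells of $X$, divided by $\prod_{Q\subseteq X}Z_Q$. On $D_0(X)$, the Boltzmann factor of each cell is bounded above, and $|Z_Q|$ is bounded below by Lemma \ref{thm:taylor}. So conditional expectation maps into $\A_0(X)$, and increases norms by a factor of at most $e^{s_0|X|}$, with $s_0$ depending only on $\beta$, $\ell$ and $r_0$. It also preserves reality and commutes with rotations. If $X$ misses $\partial\Lambda$, no spin outside $\Lambda$ occurs in $V(X)$ or $V^\bullet(X)$, so these have the required charges. Taking $s=s_0+1$ and then $\lambda$ small, we get a $0$-triple with $\|K_0\|_{0,1}\leq\eps_*$ and $\|K_0^\bullet\|_{0,1}\leq A_0$, where $A_0$ doesn't depend on $N$, $\xi$ or $U$.

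Apply Proposition \ref{thm:step} for $j=0,\dots,N-2$. Then \eqref{eqn:ratio} holds with an $(N-1)$-triple $(W,K,K^\bullet)$ whose activities have norms at most $\eps_*$ and $A_0L^{-(N-1)k^2\gamma}$. There are only $4L^2$ blocks at this scale, so on real vectors we have
$$|\Xi(K)-1|\leq e^{4L^2\eps_*}-1\leq\tfrac12,\qquad|\Xi(K,K^\bullet)|\leq\tfrac32A_0L^{-(N-1)k^2\gamma}.$$
Since $W$ is positive, the ratio is at most $3A_0L^{-(N-1)k^2\gamma}$ in absolute value. As $n=L^Nr_0$, this is the claimed bound.

Letting $n\to\infty$, we see that $e^{im\cdot\theta}$ has mean zero in every Gibbs measure whenever $p$ doesn't divide $\sum_xm_x$. This is equivalent to invariance under rotation by $2\pi/p$.
\end{proof}

\begin{remark}
We have $\rho_1(\beta)=\beta$, so Theorem \ref{thm:general} applies whenever $\beta<p^2/(8\pi)$. For $p=5$ this bound is just below $1$, while simulations give $\beta_c\approx1.12$. This is why we need large cells and Proposition \ref{thm:shift}.
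\end{remark}

\section{The XY model in a crystal field}

We now return to Theorem \ref{thm:main}. Appendix \ref{app:height} states the results of \cite{OA} that we use. They give \eqref{eqn:eta}, together with
\begin{equation}\label{eqn:stiffness}
\lim_{\ell\to\infty}\rho_\ell(\beta)=\frac1{2\pi\eta(\beta)}\qquad(\beta\geq\beta_c).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\beta_0\geq\beta_c$ and $4/p^2<\eta'<\eta(\beta_0)$, and put $\kappa=1/(2\pi\eta')$. By \eqref{eqn:stiffness}, we have $\rho_\ell(\beta_0)<\kappa<p^2/(8\pi)$ for some $\ell$. Apply Theorem \ref{thm:general} at $\beta_0$, with $R=p$ and
$$U_x=h\cos p\theta_x+(\beta-\beta_0)\big(\cos(\theta_x-\theta_{x+e_1})+\cos(\theta_x-\theta_{x+e_2})\big).$$
For all $(\beta,h)$ in a neighborhood of $(\beta_0,0)$, it shows that every Gibbs measure is invariant under rotation by $2\pi/p$. Now condition on the spins outside the open squares of side $2\lfloor n/2\rfloor$ centered at $0$ and $ne_1$. The two squares become independent, and we can use the bound with $k=1$ in each. So, in the same neighborhood,
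\begin{equation}\label{eqn:upper}
G_{\beta,h}(n)=O(n^{-\eta'}).
\end{equation}
In the other direction, Ginibre's inequality and \eqref{eqn:eta} give, for all $\beta\geq\beta_c$ and all $h$,
\begin{equation}\label{eqn:lower}
G_{\beta,h}(n)\geq G_{\beta,0}(n)=n^{-\eta(\beta)+o(1)}.
\end{equation}

Since $p\geq5$, we have $\eta(\beta_c)=1/4>4/p^2$, so we can take $\beta_0=\beta_c$. Then \eqref{eqn:upper} with $h=0$ shows that $\eta(\beta)\geq\eta'>4/p^2$ for $\beta$ slightly above $\beta_c$. Hence $\beta_p>\beta_c$.

As $\eta$ is nonincreasing, the argument applies to every $\beta_0\in[\beta_c,\beta_p)$. Covering $[\beta_c,\beta_1]\times\{0\}$ by finitely many of the neighborhoods proves (a). For (b), take $\beta_0=\beta$ and $\eta'>\eta(\beta)-\eps$, and combine \eqref{eqn:upper} with \eqref{eqn:lower}.
\end{proof}

\section{Directions for further study}

The analysis of \cite{JKKN} also predicts that any nonzero field orders the model when $\eta(\beta)<4/p^2$. This would show that $\beta_p$ can't be replaced by a larger number in Theorem \ref{thm:main}. In that range the factor $L^{2-p^2\gamma}$ in the proof of Proposition \ref{thm:step} is large, so a different argument is needed.

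Our proof requires $|h|$ to be small. Ginibre's inequality shows that the absence of order passes from stronger fields to weaker ones, but not the reverse, so Theorem \ref{thm:main} doesn't decide whether the five-state and six-state clock models on $\Z^2$ have an intermediate phase.

Finally, (b) only locates the decay exponent up to an error that vanishes with $h$. To show that an exponent exists for fixed $h\neq0$, one would have to follow the effect of the neutral factors $e^{g_i(Y)}$ on the stiffness, which we have only bounded.

\appendix
\section{Appendix: The stiffness and the dual height function}\label{app:height}

Consider functions $\varphi:\{0,\dots,\ell-1\}^2\to2\pi\Z$, modulo constants, with weight
$$\prod_{x\sim y}I_{(\varphi_x-\varphi_y)/2\pi}(\beta),$$
where $e^{\beta\cos\theta}=\sum_nI_n(\beta)e^{in\theta}$. Let $a_\ell(\beta)$ be the variance of the difference between the averages of $\varphi$ on two opposite sides of the square. We use the following results of \cite{OA}; see its Section 1.2 for a guide to where they are proved.
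\begin{enumerate}
\item The limit $a(\beta)=\lim_{\ell\to\infty}a_\ell(\beta)$ exists and is finite.
\item If $a(\beta)>0$, then $G_{\beta,0}(n)=n^{-2\pi/a(\beta)+o(1)}$. If $a(\beta)=0$, then $G_{\beta,0}(n)$ decays faster than any power.
\item We have $a(\beta_c)=8\pi$.
\end{enumerate}
For $\beta\geq\beta_c$, the lower bound $1/(8n)$ of \cite{vEL} rules out $a(\beta)=0$. This gives \eqref{eqn:eta}, with $\eta=2\pi/a$.

To deduce \eqref{eqn:stiffness}, we compute $Z_Q(z)$ for $z_x=itx_1$. The edges in $\partial Q$ give a factor $\exp(\beta\ell\cosh t+\beta\ell)$. Expand the weights of the other edges in Fourier series. Integrating the interior spins leaves
$$\sum_n\prod_eI_{n_e}(\beta)\,\exp\Big(-t\sum_{e\text{ horizontal}}n_e\Big),$$
where $n$ runs over integer currents on these edges with no divergence at interior sites. Such currents are exactly the rotated gradients of integer functions $\varphi/2\pi$ on the $\ell^2$ faces of $Q$, taken modulo constants. Along each column of faces, the sum of the horizontal currents telescopes. So the sum in the exponent is, up to sign, $\ell/2\pi$ times the difference between the top and bottom averages of $\varphi$. Taking two derivatives of the logarithm at $t=0$, we find
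$$\rho_\ell(\beta)=\frac{a_\ell(\beta)}{4\pi^2}+\frac\beta\ell ,$$
and \eqref{eqn:stiffness} follows.

\end{document}
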